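\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{ex}[prop]{Example}
\newtheorem{const}[prop]{Construction}

\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\val}{val}
\newcommand{\GG}{\mathbb G}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
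\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\hx}{\hat x}

\title[Stability for arbitrary linear algebraic groups]{The Hilbert--Mumford and Kempf--Ness Theorems for Arbitrary Linear Algebraic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Motivated by moduli of unstable objects, we characterise the stable and semistable points for a linearised action of any linear algebraic group in characteristic zero. No grading, stabiliser assumption or finite generation of invariants is needed. The Hilbert--Mumford criterion holds once one-parameter subgroups are replaced by tensor filtrations which are not required to be exact. Over the complex numbers, the Kempf--Ness theorem holds once elements of the group are replaced by loops in the group. We also construct optimal destabilising filtrations and describe the points which invariants fail to separate. The results apply to the parabolic action on every unstable HKKN stratum, and so to sheaves of every Harder--Narasimhan type.
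\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In Geometric Invariant Theory (GIT) \cite{Mumford}, stable and semistable points are defined using invariant sections. For a reductive group, two theorems characterise these points without reference to invariants. The Hilbert--Mumford criterion uses the weights of one-parameter subgroups (1-PSs), and the Kempf--Ness theorem \cite{KN} uses the length of a vector along its orbit.

Non-reductive groups appear as soon as one tries to classify the unstable points. These points form the HKKN strata $S_\beta\cong G\times^{P_\beta}Y_\beta^{ss}$ \cite{Kempf,Kirwan}, so one has to take a quotient by a parabolic group $P_\beta$; moduli of sheaves of fixed Harder--Narasimhan (HN) type are the main example \cite{HK,HJ}. Both theorems fail for non-reductive groups. A unipotent group, for instance, has no non-trivial 1-PSs and all its orbits in a representation are closed, and yet its invariants can have many common zeros.

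The known substitutes come with hypotheses. Doran and Kirwan \cite{DK} compute the stable locus from a \emph{reductive envelope}, provided a sufficiently good envelope exists (see also \cite{Handbook}). The $\widehat U$-theorem of B\'erczi, Doran, Hawes and Kirwan \cite{BDHK,BDHK2} needs a grading of the unipotent radical, a linearisation adapted to this grading and control of the unipotent stabilisers. Hoskins and Jackson \cite{HJ} quotient by parabolic groups in stages under further stabiliser assumptions, and point out that these often fail for sheaves. The strongest results in this direction are due to Modin \cite{Modin}, Hamilton, Hoskins and Jackson \cite{HHJ}, and Cooper and Modin \cite{CM}. They still require a grading, and unipotent stabilisers which do not jump. On the analytic side, there are moment map descriptions under the hypotheses of the $\widehat U$-theorem \cite{BK}, and for unipotent groups in terms of an auxiliary reductive action \cite{GM}.

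In this paper we prove versions of both theorems which give necessary and sufficient conditions for every linear algebraic group.

\subsection{The Hilbert--Mumford criterion}

Let $H$ be a linear algebraic group and $\Gamma$ a totally ordered abelian group. A \emph{tensor filtration} $\lambda$ of $H$ puts a decreasing $\Gamma$-indexed filtration on the vector space underlying each representation of $H$, compatibly with $H$-equivariant maps and with tensor products. We write $\wt_\lambda(w)$ for the deepest step containing a vector $w$, and call $\lambda$ \emph{real} if $\Gamma=\RR$. The usual definition also asks that $\lambda$ be exact, and the exact $\ZZ$-indexed tensor filtrations are those defined by 1-PSs \cite[IV.2]{Saavedra}. We do not impose exactness. This makes no difference when $H$ is reductive, as then every short exact sequence splits.

Let $H$ act on a projective scheme $X$ with a very ample linearisation $\cL$. For $x\in X$ and $\gamma\in\Gamma$, we write $\mu(x,\lambda)\le\gamma$ if
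\[ \wt_\lambda(s)\le r\gamma\quad\text{for all } r\ge0 \text{ and all } s\in H^0(X,\cL^{\otimes r})\text{ with } s(x)\ne0. \]
For real $\lambda$, let $\mu(x,\lambda)\in\RR\cup\{\infty\}$ be the least such $\gamma$. For a 1-PS this is Mumford's weight. The same definition works when $X$ is only projective over an affine scheme (Definition \ref{def mu}).

\begin{thm}\label{thm HM}
Let a linear algebraic group $H$ act linearly on a projective-over-affine scheme $X$, and let $x\in X$.
\begin{enumerate}[label=\roman*)]
\item The point $x$ is not semistable if and only if $\mu(x,\lambda)\le\gamma$ for some tensor filtration $\lambda$ and some $\gamma<0$.
\item The point $x$ is stable if and only if $\mu(x,\lambda)>0$ for every non-trivial real tensor filtration $\lambda$.
\end{enumerate}
\end{thm}

Here $x$ is semistable if some invariant section of positive degree does not vanish at $x$, and stability is the notion of \cite{DK,Handbook}; see Definition \ref{def stable}. Non-exact tensor filtrations arise from nilpotent elements of $\Lie H$, from arcs in $H$ and from principal $H$-bundles on curves. They can also be added, and Example \ref{ex sum} shows that a sum may detect instability which no arc detects. Remark \ref{rmk needed} shows that the set of tests is essentially as small as possible.

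Two further parts of the reductive theory carry over. Theorem \ref{thm Kempf} extends Kempf's theorem on optimal destabilising 1-PSs, and Theorem \ref{thm Sequiv} describes the points which invariants do not separate.

\subsection{The Kempf--Ness theorem}

Let $V$ be a complex representation of $H$ with a Hermitian norm $\|-\|$. After adding a summand, which does not affect the stability of a vector, we may assume that $V$ is faithful and $\GL(V)/H$ is quasi-affine. We call such a representation \emph{observable}. By a \emph{loop} in $H$ we mean a step function $h:S^1\to H$. A loop defines a Hermitian norm $q_h$ on $V$ by
\begin{equation}\label{eq loop norm}
q_h(v)^2:=\inf\Big\{\int_{S^1}\|h(z)p(z)\|^2\ :\ p\in V[z],\ p(0)=v\Big\},
\end{equation}
where $S^1$ has its invariant probability measure. For a constant loop, $q_h(v)=\|hv\|$.

\begin{thm}\label{thm KN}
Let $V$ be an observable representation of a complex linear algebraic group $H$, and let $\cQ$ be the closure of the set of norms $q_h$ in the space of Hermitian norms on $V$.
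\begin{enumerate}[label=\roman*)]
\item A vector $v\in V$ is stable if and only if $\{q\in\cQ:q(v)\le c\}$ is compact for every $c$.
\item If $v\neq 0$ is stable, then
\[ \inf_h\,q_h(v)=\sup_f\Big(\frac{|f(v)|}{\|f\|_\infty}\Big)^{1/\deg f}, \]
where $f$ runs over the non-constant homogeneous $H$-invariant polynomials and $\|f\|_\infty$ is the maximum of $|f|$ on the unit ball.
\item The set $\cQ$ is geodesically convex, and the geodesic rays in $\cQ$ starting at $\|-\|$ correspond to the filtrations of $V$ induced by real tensor filtrations.
\end{enumerate}
\end{thm}

By Corollary \ref{cor linear}, stability on any $X$ reduces to stability in a representation. Part iii) produces the filtrations needed in Theorem \ref{thm HM} ii) directly from the elements of $H$.

\subsection{Applications}

For an unstable stratum we obtain the following statement, whose terms are defined in \S\ref{sec strata}.

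\begin{thm}\label{thm strata}
Let $S_\beta\cong G\times^{P_\beta}Y_\beta^{ss}$ be an unstable HKKN stratum for a linear action of a reductive group $G$ on a projective scheme. Let $Y\subset Y_\beta^{ss}$ be a closed $P_\beta$-invariant subscheme and let $\chi$ be any character of $P_\beta$.
\begin{enumerate}[label=\roman*)]
\item A point $y\in Y$ is $\chi$-semistable if and only if $\langle\lambda,\chi\rangle\ge0$ for every tensor filtration $\lambda$ of $P_\beta$ with a limit at $y$.
\item It is $\chi$-stable if and only if $\langle\lambda,\chi\rangle>0$ for every non-trivial real tensor filtration with a limit at $y$. These points form an open set with a quasi-projective geometric quotient.
\item The real tensor filtrations with a limit at some point of $Y$ are all exact if and only if the unipotent radical of $P_\beta$ acts freely on $Y$.
\end{enumerate}
\end{thm}

Part iii) identifies the basic stabiliser assumption of non-reductive GIT as the condition under which the additional tests disappear.

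These results characterise the (semi)stable loci, but they do not make the invariants finitely generated, which is false in general \cite{Nagata}. In particular they do not replace the projectivity theorems of \cite{BDHK,HJ,HHJ}. Nor do we reduce the criterion for sheaves to a finite list of slope inequalities.

\subsection{Overview of the paper}

In \S\ref{sec GIT} we recall what we need from GIT, and in \S\ref{sec filt} we introduce tensor filtrations and prove a compactness lemma for them. Theorem \ref{thm HM} is proved in \S\ref{sec HM}. Finitely many of the axioms for a tensor filtration can be recorded by one vector in a representation of a reductive group, and we apply the reductive criterion there before passing to a limit. Each step is a form of the reductive envelope construction of \cite{DK}. Using all representations at once is in the spirit of the pro-reductive envelope of Andr\'e, Kahn and O'Sullivan \cite{AK,OS}.

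Theorem \ref{thm KN} is proved in \S\ref{sec KN}. The norms $q_h$ are classical in prediction theory \cite{WM} and in complex interpolation \cite{CCRSW}. To show that there are enough of them, we combine Poletsky's theorem on analytic discs with Demailly's method \cite{Demailly} of approximating plurisubharmonic functions. Unstable strata are treated in \S\ref{sec strata}.

\subsection*{Notation and Conventions}
Schemes are of finite type over an algebraically closed field $k$ of characteristic zero, and points are closed points. Representations and subrepresentations are finite dimensional, and an $H$-map is an equivariant linear map. Throughout, $H$ is a linear algebraic group with unipotent radical $U$.

\section{Geometric invariant theory}\label{sec GIT}

\subsection{Stable and semistable points}

By a linear action on a projective-over-affine scheme we mean that $X=\Proj R$, where $R=\bigoplus_{r\ge0}R_r$ is a finitely generated graded algebra, generated by $R_0$ and $R_1$, on which $H$ acts rationally. Any ample linearisation on a projective scheme has a power whose section ring is of this form. For $x\in X$ we write $\hx:R\to k$ for a lift of $x$ to $\Spec R$.

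\begin{defn}\label{def stable}
A point $x\in X$ is \emph{semistable} if $f(x)\ne0$ for some $f\in R_r^H$ with $r>0$. It is \emph{stable} if $f$ can be chosen so that $H$ acts on $X_f$ with finite stabilisers and $X_f\to\Spec\cO(X_f)^U$ is a principal $U$-bundle.
\end{defn}

For irreducible varieties this is the stable locus of \cite[Definition 3.3.2]{Handbook}, and for reductive $H$ these are Mumford's semistable and properly stable points. The orbits in $X_f$ are closed, as they all have the same dimension.

\begin{lemma}\label{lem exact}
Let $Y$ be an affine $H$-scheme. If $Y\to\Spec\cO(Y)^U$ is a principal $U$-bundle, then taking $H$-invariants is exact on $H$-equivariant $\cO(Y)$-modules. The converse holds if all stabilisers are finite.
\end{lemma}
\begin{proof}
For a principal bundle, taking $U$-invariants is exact by descent, and $H/U$ is linearly reductive. Conversely, suppose that taking global sections is exact on quasi-coherent sheaves on $[Y/H]$. The same then holds on $[Y/U]$, as $[Y/U]\to[Y/H]$ is affine. Finite subgroups of $U$ are trivial, so $[Y/U]$ is an algebraic space. It is affine by Serre's criterion \cite[\S3]{Alper}.
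\end{proof}

For $f$ as in the definition of stability, $H/U$ acts on the affine scheme $X_f/U$ with finite stabilisers. Hence $X_f\to\Spec\cO(X_f)^H$ is a geometric quotient. These quotients glue to a quasi-projective geometric quotient of the stable locus, as in \cite{Handbook}.

\subsection{Reductive groups}

We use the following standard facts.

\begin{thm}[{\cite{Mumford}, \cite[Theorem 1.4]{Kempf}}]\label{thm red}
Let a reductive group $G$ act on an affine variety $Y$, and let $y\in Y$.
\begin{enumerate}
\item Disjoint closed invariant subsets of $Y$ are separated by an invariant function.
\item If a closed invariant subset $B$ meets $\overline{Gy}$, then $\lim_{s\to0}\rho(s)y\in B$ for some 1-PS $\rho$.
\item If no non-trivial 1-PS has a limit at $y$, then $Gy$ is closed and the stabiliser of $y$ is finite.
\end{enumerate}
\end{thm}

\subsection{Observable representations}\label{sec obs}

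For a closed subgroup $H$ of a linear algebraic group $G$, the following are equivalent by \cite{BBHM} (see also \cite[Theorem 2.1]{Grosshans}):
\begin{enumerate}
\item $G/H$ is quasi-affine;
\item $H$ is the stabiliser of a vector in a representation of $G$;
\item every representation of $H$ embeds in a representation of $G$.
\end{enumerate}
A faithful representation $V$ of $H$ is \emph{observable} if these conditions hold for $G=\GL(V)$.

Every representation is a direct summand of an observable one. To see this, first enlarge it to a faithful representation $V_1$. By Chevalley's theorem, $H$ is the stabiliser of a line $\ell$ in a representation $T$ of $\GL(V_1)$. Then $H$ is the stabiliser of the inclusion $\ell\to T$ in $\GL(V_1)\times\GL(\ell)$. This reductive subgroup of $\GL(V_1\oplus\ell)$ has affine quotient, and (3) is transitive, so $V_1\oplus\ell$ is observable.

A \emph{tensor space} of $V$ is a finite direct sum of spaces $V^{\otimes a}\otimes(V^*)^{\otimes b}$, and its elements are called \emph{tensors}. Every representation of $\GL(V)$ embeds in a tensor space.

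\section{Tensor filtrations: definitions and examples}\label{sec filt}

\subsection{Tensor filtrations}

Let $\Gamma$ be a totally ordered abelian group. A \emph{$\Gamma$-filtration} of a finite dimensional vector space $W$ is a function $\wt:W\to\Gamma\cup\{\infty\}$ of the form
\[ \wt\Big(\sum c_ie_i\Big)=\min\{a_i:c_i\ne0\} \]
for some basis $(e_i)$, which we call \emph{adapted}, and some \emph{weights} $a_i\in\Gamma$. We put $F^\gamma W=\{\wt\ge\gamma\}$ and $F^{>\gamma}W=\{\wt>\gamma\}$. Tensor products and duals are filtered by adding and by negating the weights of adapted bases. A linear map is \emph{filtered} if it does not decrease weights, or equivalently if it has non-negative weight as a tensor. Any two filtrations of $W$ have a common adapted basis, since this holds for any two flags.

\begin{defn}
A \emph{tensor filtration} $\lambda$ of $H$ with values in $\Gamma$ is a $\Gamma$-filtration $\wt_\lambda$ of every representation of $H$, such that:
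\begin{enumerate}[label=(F\arabic*)]
\item every $H$-map $W\to W'$ is filtered;
\item the filtration of $W\otimes W'$ is the tensor product of those of $W$ and $W'$.
\end{enumerate}
It is \emph{trivial} if all its weights are zero, and \emph{exact} if each functor $W\mapsto F^\gamma W$ is exact.
\end{defn}

The subspaces $F^\gamma W$ need not be $H$-invariant. By (F1), $\lambda$ is compatible with direct sums. The trivial representation has weight zero since $k\otimes k\cong k$, so invariant vectors have non-negative weight. Moreover $W^*$ carries the dual filtration. Indeed, we can choose dual bases of $W$ and $W^*$ which are both adapted, with weights $a_i$ and $b_i$. Evaluation then gives $a_i+b_i\le0$, and coevaluation gives $a_i+b_i\ge0$. For a given $W$, this argument uses only finitely many instances of (F1) and (F2).

\begin{ex}\label{ex filt}\
\begin{enumerate}
\item A 1-PS $\rho$ of $H$ defines an exact tensor filtration, in which $F^aW$ is the sum of the weight spaces of weight at least $a$. The limit $\lim_{s\to0}\rho(s)w$ exists if and only if $\wt_\rho(w)\ge0$.
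\item A nilpotent element $N\in\Lie H$ defines the monodromy filtration $\lambda_N$ \cite[\S1.6]{Deligne}. On a Jordan block with basis $w,Nw,\dots,N^mw$ its weights are $-m,-m+2,\dots,m$. In particular $\ker N\subset F^0$.
\item An arc $h\in H(k(\!(z)\!))$ defines
\[ \wt_h(w)=\max\{\val(hp):p\in W[[z]],\ p(0)=w\}. \]
Here (F1) is clear. A Smith normal form for $h$ on $W$ gives an adapted basis, and taking tensor products of Smith normal forms gives (F2).
\item Let $E$ be a principal $H$-bundle on a smooth projective curve, trivialised at a point. The HN filtrations of the associated vector bundles, indexed by slope and restricted to this point, form a tensor filtration. See \cite{Andre} for slope filtrations which are not exact.
\item Two real tensor filtrations $\lambda$ and $\lambda'$ have a \emph{sum}, given by
\[ F^c_{\lambda+\lambda'}W=\sum_{a+b\ge c}F^a_\lambda W\cap F^b_{\lambda'}W. \]
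This formula gives (F1). The weights add in a common adapted basis, which gives (F2). We have $\wt_{\lambda+\lambda'}\ge\wt_\lambda+\wt_{\lambda'}$.
\end{enumerate}
\end{ex}

\subsection{Hilbert--Mumford weights}

\begin{defn}\label{def mu}
For $x\in X=\Proj R$ and $\gamma\in\Gamma$, we write $\mu(x,\lambda)\le\gamma$ if
\[ \wt_\lambda(\hx|_W)\ge-r\gamma\quad\text{in } W^* \]
for every $r\ge0$ and every subrepresentation $W\subset R_r$. Equivalently, every $s\in W$ with $s(x)\ne0$ has weight at most $r\gamma$ in $W$. For real $\lambda$, we let $\mu(x,\lambda)$ be the least such $\gamma$, or $\infty$ if there is none.
\end{defn}

\begin{ex}\label{ex affine}
Let $Y$ be affine and let $k_\chi$ be the representation given by a character $\chi$. Then $Y=\Proj R$ with $R_r=\cO(Y)\otimes k_\chi^{\otimes r}$, as in \cite{King}. Let $\langle\lambda,\chi\rangle$ be the weight of $\lambda$ on $k_\chi$. We say that $\lambda$ \emph{has a limit at} $y\in Y$ if evaluation at $y$ has non-negative weight in $W^*$ for every subrepresentation $W\subset\cO(Y)$. By (F1), this means that $\wt_\lambda(\sigma(y))\ge0$ for every equivariant morphism $\sigma$ from $Y$ to a representation. Taking $r=0$, and then $r=1$ with $W$ spanned by the constant function, we find
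\[ \mu(y,\lambda)\le\gamma\iff\lambda\text{ has a limit at } y\text{ and }\langle\lambda,\chi\rangle\le\gamma. \]

Stability of a vector $v$ in a representation will always refer to the trivial character. An equivariant morphism between representations has the form $v\mapsto\sum_j\sigma_j(v^{\otimes j})$ for $H$-maps $\sigma_j$, so $\lambda$ has a limit at $v$ if and only if $\wt_\lambda(v)\ge0$. Thus Theorem \ref{thm HM} says that $v$ is stable if and only if $\wt_\lambda(v)<0$ for every non-trivial real $\lambda$.
\end{ex}

\begin{ex}\label{ex sum}
Let $H=\{t\in\GG_a^3:t_1+t_2+t_3=0\}$. Let $V_i$ have basis $e_i,f_i$, with $te_i=e_i$ and $tf_i=f_i+t_ie_i$. The vector
\[ v=(e_1\otimes f_2,\ e_1\otimes f_3)\in(V_1\otimes V_2)\oplus(V_1\otimes V_3) \]
has a closed orbit and trivial stabiliser. An arc $t$ gives $e_i$ and $f_i$ the weights $a_i$ and $-a_i$, where $a_i=\max(0,-\val t_i)$. The relation $t_1+t_2+t_3=0$ forces $a_1\le\max(a_2,a_3)$, so
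\[ \wt_t(v)=\min(a_1-a_2,\,a_1-a_3)\le0. \]
Hence no arc in $H$ moves $v$, or even an arc through $v$, to the origin. However, there are arcs with $(a_1,a_2,a_3)$ equal to $(1,1,0)$ and to $(1,0,1)$. The sum of their filtrations has weights $(2,1,1)$ and gives $v$ weight $1$. By (F1) and (F2), every homogeneous invariant of positive degree vanishes at $v$.
\end{ex}

\subsection{Limits of filtrations}\label{sec limits}

Fix an observable representation $V$. For a real filtration, let $\|\lambda\|$ be the Euclidean norm of its list of weights on $V$. Fix also a set $\cS$ of representations which is closed under tensor products and duals, and which contains $V$, a copy of every representation and every subrepresentation of each $R_r$. To define a tensor filtration it suffices to define it on $\cS$.

For each $W\in\cS$, choose injective $H$-maps $\iota_W$ and $\iota'_W$ from $W$ and $W^*$ to tensor spaces of $V$. If real filtrations of $V$ and $W$ make these two maps filtered, then
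\begin{equation}\label{eq bound}
|a|\le C_W\|\lambda\|\quad\text{for every weight } a \text{ of } W,
\end{equation}
where $C_W$ depends only on the chosen tensor spaces. In particular, a real tensor filtration is trivial if and only if $\|\lambda\|=0$.

Let $\cU$ be an ultrafilter on a set $I$; we say that a property holds for \emph{almost all} $\alpha\in I$ if it holds on a member of $\cU$. We form the field $k'=k^I/\cU$ and the ordered group $\Gamma'=\RR^I/\cU$. As $k$ is algebraically closed, any $k$-algebra homomorphism from a subalgebra of $k'$ to $k$ extends to a valuation ring $O$ of $k'$ with residue field $k$. Let $O\supset k$ be any valuation ring of $k'$ with residue field $k$.

\begin{lemma}\label{lem limit}
For each $\alpha\in I$, let $\wt_\alpha$ be a real filtration of every $W\in\cS$. Suppose that each single instance of {\rm(F1)} and {\rm(F2)} holds for almost all $\alpha$. Then there is a tensor filtration $\lambda$ with values in $\Gamma'$ such that, for every $W\in\cS$:
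\begin{enumerate}[label=\rm(\alph*)]
\item the ordered list of weights of $\lambda$ on $W$ is the class of the ordered lists of weights of the $\wt_\alpha$;
\item if $(w_\alpha)\in W\otimes k'$ lies in $W\otimes O$ and reduces to $w\in W$, then $\wt_\lambda(w)\ge(\wt_\alpha(w_\alpha))$.
\end{enumerate}
If the weights on each $W$ are bounded for almost all $\alpha$, then the same holds for a real tensor filtration, with classes in $\Gamma'$ replaced by limits along $\cU$.
\end{lemma}
\begin{proof}
We have $W\otimes k'=W^I/\cU$, and the $\wt_\alpha$ define a $\Gamma'$-filtration of this space. These filtrations satisfy (F1) and (F2). Let $F^\gamma W$ be the image in $W$ of $F^\gamma(W\otimes k')\cap(W\otimes O)$. Then (F1) and (b) are immediate.

Finitely generated torsion free $O$-modules are free. Hence $W\otimes O$ has an $O$-basis which is adapted to the filtration of $W\otimes k'$. The reduction of any such basis is an adapted basis of $W$ with the same weights, which gives (a). The tensor product of two such bases is again such a basis, which gives (F2).

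For the last statement, apply to all weights the order preserving homomorphism $\lim_\cU$ from the bounded elements of $\Gamma'$ to $\RR$.
\end{proof}

When $I$ is a directed set, we always take $\cU$ to contain the sets $\{\alpha:\alpha\ge\alpha_0\}$.

\section{The Hilbert--Mumford criterion: proof and consequences}\label{sec HM}

\subsection{Stable points have positive weights}

\begin{lemma}\label{lem cov}
Let $x\in X$ be stable with stabiliser $H_x$, let $W$ be a representation and let $w\in W^{H_x}$. Then there are $r>0$ and an $H$-map $\sigma:W^*\to R_r$ with $\hx\circ\sigma=w$.
\end{lemma}
\begin{proof}
Take $f\in R_d^H$ as in Definition \ref{def stable}. The orbit $Hx\cong H/H_x$ is closed in $X_f$. By Lemma \ref{lem exact}, the restriction map
\[ (\cO(X_f)\otimes W)^H\to(\cO(H/H_x)\otimes W)^H=W^{H_x} \]
is surjective. Now $\cO(X_f)$ is the direct limit of the spaces $R_{nd}$ under multiplication by $f$, and invariants commute with direct limits. So a preimage of $w$ comes from $(R_{nd}\otimes W)^H$ for some $n>0$, and a scalar multiple of this element is the required map.
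\end{proof}

\begin{lemma}\label{lem neg}
Let $A\subset\GL(V)$ be a finite group and give $V$ any real filtration with a non-zero weight. Then there is an $A$-invariant tensor of negative weight.
\end{lemma}
\begin{proof}
Replacing $V$ by $V^*$ if necessary, we may assume that the smallest weight $a$ is negative. For general $v\in V$, none of the vectors $gv$ with $g\in A$ lies in $F^{>a}V$. Let $m=|A|$. The symmetrisation of $\bigotimes_{g\in A}gv$ is $A$-invariant. Its image in $\Sym^m(V/F^{>a}V)$ is a product of non-zero vectors, so it has weight $ma<0$.
\end{proof}

\subsection{Reductive approximations}

\begin{const}\label{const approx}
An \emph{approximation} $\alpha$ consists of
\begin{itemize}
\item a finite subset $\cW\subset\cS$ containing $V$,
\item a finite set of $H$-maps between members of $\cW$,
\item a finite set of pairs $(W,r)$ with $W\in\cW$ and $W\subset R_r$, such that these subspaces generate $R$.
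\end{itemize}
Approximations form a directed set under inclusion. We put $G_\alpha=\prod_{W\in\cW}\GL(W)$, which contains $H$ diagonally. Fix a tensor $t_0$ whose stabiliser in $\GL(V)$ is $H$. Let $t_\alpha$ be the tuple consisting of
\begin{itemize}
\item $t_0$, and the maps $\iota_W$ and $\iota_W'$ for $W\in\cW$,
\item the chosen $H$-maps,
\item the identity maps $W\otimes W'\to W''$ and $W''\to W\otimes W'$, whenever $W$, $W'$ and $W''=W\otimes W'$ all lie in $\cW$.
\end{itemize}
We view $t_\alpha$ as a vector in a representation $T_\alpha$ of $G_\alpha$. In the last item, $G_\alpha$ acts on $W\otimes W'$ through $\GL(W)\times\GL(W')$ and on $W''$ through $\GL(W'')$.

Finally, let $E_\alpha=\bigoplus_{(W,r)}W^*$, and grade $\cO(E_\alpha)$ by giving $W$ degree $r$. There is a graded $H$-equivariant closed embedding $\Spec R\subset E_\alpha$.
\end{const}

The stabiliser of $t_\alpha$ in $G_\alpha$ is exactly $H$. Indeed, if $(g_W)$ fixes $t_\alpha$, then $g_V\in H$ because it fixes $t_0$, and the equation $\iota_Wg_W=g_V\iota_W$ determines $g_W$.

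A 1-PS $\rho$ of $G_\alpha$ filters each $W\in\cW$, and we filter the other members of $\cS$ trivially. If $\wt_\rho(t_\alpha)\ge0$, then \eqref{eq bound} holds for all $W\in\cW$, as do the instances of (F1) and (F2) recorded in $t_\alpha$. Therefore Lemma \ref{lem limit} applies to any family $(\rho_\alpha)$ with $\wt_{\rho_\alpha}(t_\alpha)\ge0$.

\begin{prop}\label{prop approx}
Let $x\in X$ and let $\alpha$ be an approximation. For a 1-PS $\rho$ of $G_\alpha$ and $\gamma\in\ZZ$, consider the conditions
\begin{equation}\label{eq cond}
\wt_\rho(t_\alpha)\ge0\quad\text{and}\quad\wt_\rho(\hx|_W)\ge-r\gamma\ \text{ for all pairs }(W,r)\text{ in }\alpha.
\end{equation}
\begin{enumerate}
\item If $x$ is not semistable, then \eqref{eq cond} holds for some $\rho$ and some $\gamma<0$.
\item If $x$ is not stable, then \eqref{eq cond} holds for some non-trivial $\rho$ and $\gamma=0$.
\end{enumerate}
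\end{prop}
\begin{proof}
We omit $\alpha$ from the notation. Let $\widetilde G=G\times\GG_m$ act on
\[ Y=E\times\overline{Gt}\times\mathbb A^1, \]
where $\GG_m$ acts with weight $r$ on the summand of $E$ indexed by $(W,r)$, trivially on $T$ and with weight $-1$ on $\mathbb A^1$. Let $u$ be the coordinate on $\mathbb A^1$ and put $y=(\hx,t,1)$. A 1-PS $(\rho,\gamma)$ of $\widetilde G$ has a limit at $y$ if and only if $\gamma\le0$ and \eqref{eq cond} holds.

A $\widetilde G$-invariant function on $Y$ has the form $\sum_dF_du^d$, where $F_d$ is a $G$-invariant function on $E\times\overline{Gt}$ of degree $d$ on $E$. Each $F_d(-,t)$ restricts to an element of $R_d^H$.

Suppose that $x$ is not semistable. An invariant function vanishing on $\{u=0\}$ has $F_0=0$, and so it vanishes at $y$. By Theorem \ref{thm red} (1), the orbit closure of $y$ meets $\{u=0\}$. Theorem \ref{thm red} (2) then gives a 1-PS $(\rho,\gamma)$ with a limit at $y$ and $\gamma<0$. This proves (1).

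For (2), suppose that no non-trivial $\rho$ satisfies \eqref{eq cond} with $\gamma=0$; we show that $x$ is stable. Let $(\rho,\gamma)$ have a limit at $y$. As $\gamma\le0$, the conditions \eqref{eq cond} also hold with $\gamma$ replaced by $0$, so $\rho$ is trivial. Since $\hx|_W\ne0$ for some pair with $r>0$, it follows that $\gamma=0$. By Theorem \ref{thm red} (3), $y$ has a closed orbit and a finite stabiliser.

Consider the open subset
\[ Y^\circ=E\times Gt\times\GG_m\cong\widetilde G\times^HE \]
of $Y$, and let $B\subset Y$ be the complement of the set of points of $Y^\circ$ with finite stabiliser. Then $B$ is closed, invariant and disjoint from the orbit of $y$. So some invariant function vanishes on $B$ but not at $y$. As $B$ is preserved by rescaling $u$, we may take this function to be a single term $F_du^d$. We have $d>0$, because $B$ contains $\{u=0\}$.

Put $f=F_d(-,t)$, so that $f(x)\ne0$. The non-vanishing locus of $F_du^d$ is affine and lies in $Y^\circ$, where it equals $\widetilde G\times^HE_f$. As $\widetilde G$ is reductive, taking $H$-invariants is exact on equivariant $\cO(E_f)$-modules. Also $H$ acts on $E_f$ with finite stabilisers. Both properties pass to the closed subscheme $Y'=\{f=1\}$ of $\Spec R$. They then pass to $X_f$, because $Y'\to X_f$ is an $H$-equivariant principal bundle for the group of $d$th roots of unity. By Lemma \ref{lem exact}, $x$ is stable.
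\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm HM}]
If $f\in R_r^H$ with $r>0$ does not vanish at $x$, then $f$ has weight zero in the subrepresentation $kf$. So $\mu(x,\lambda)\le\gamma$ implies $\gamma\ge0$.

Conversely, let $x$ be not semistable. Choose $(\rho_\alpha,\gamma_\alpha)$ as in Proposition \ref{prop approx} (1) for every approximation $\alpha$. Let $\lambda$ be the tensor filtration given by Lemma \ref{lem limit}, and let $\gamma\in\Gamma'$ be the class of $(\gamma_\alpha)$, which is negative. Given $W\subset R_r$, for almost all $\alpha$ the pair $(W,r)$ belongs to $\alpha$ and the member $W^*$ of $\cS$ carries the dual filtration. Hence $\wt_\lambda(\hx|_W)\ge-r\gamma$ by Lemma \ref{lem limit} (b). This proves i).

Now let $x$ be stable and let $\lambda$ be real and non-trivial, so that $\|\lambda\|\ne0$. By Lemma \ref{lem neg}, some tensor space $W$ contains an $H_x$-invariant vector $w$ of negative weight. Choose $\xi\in W^*$ of positive weight with $\xi(w)\ne0$, and choose $\sigma:W^*\to R_r$ as in Lemma \ref{lem cov}. The section $\sigma(\xi)$ does not vanish at $x$, and it has positive weight in $\sigma(W^*)$ by (F1). Hence $\mu(x,\lambda)>0$.

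Finally, let $x$ be not stable, and choose $\rho_\alpha$ as in Proposition \ref{prop approx} (2). By \eqref{eq bound} we have $\|\rho_\alpha\|\ne0$. After dividing all weights by $\|\rho_\alpha\|$, the weights on each $W$ are bounded by $C_W$ for almost all $\alpha$. Lemma \ref{lem limit} gives a real tensor filtration $\lambda$, with $\|\lambda\|=1$ by (a) and $\mu(x,\lambda)\le0$ by (b).
\end{proof}

\begin{cor}\label{cor linear}
A point $x\in X$ is stable if and only if the vector $\hx|_W\in W^*$ is stable for some graded subrepresentation $W\subset R$. A vector in a direct summand of a representation is stable in the summand if and only if it is stable in the whole representation.
\end{cor}
\begin{proof}
We have $\mu(x,\lambda)\le0$ if and only if $\wt_\lambda(\hx|_W)\ge0$ for all graded $W$. So $x$ is stable if some $\hx|_W$ is stable. If none is, choose for each $W$ a real $\lambda_W$ of norm one with $\wt_{\lambda_W}(\hx|_W)\ge0$. By (F1), the same inequality holds for every subrepresentation of $W$. The limit $\lambda$ of the $\lambda_W$ has norm one and $\mu(x,\lambda)\le0$, so $x$ is not stable. The second statement holds because tensor filtrations are compatible with direct sums.
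\end{proof}

\subsection{Optimal filtrations and S-equivalence}

Let $M(x)$ be the infimum of $\mu(x,\lambda)$ over the real tensor filtrations with $\|\lambda\|=1$. The function $M$ is $H$-invariant. It never takes the value $-\infty$, by \eqref{eq bound} applied to a subrepresentation of $R_1$ which does not vanish at $x$.

\begin{thm}\label{thm Kempf}
The following statements hold.
\begin{enumerate}
\item If $M(x)$ is finite, then it is attained. In particular, $x$ is stable if and only if $M(x)>0$.
\item For every $c\in\RR$, the set $\{x\in X:M(x)\le c\}$ is closed.
\item If $M(x)<0$, then all the $\lambda$ which attain $M(x)$ induce the same filtration of $V$.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), apply Lemma \ref{lem limit} to a minimising sequence.

For (2), let $S\subset\Spec R$ be the set of lifts of points with $M\le c$, and suppose that $\hx$ lies in an irreducible component $Z$ of $\overline S$. Choose an ultrafilter on $I=S\cap Z$ containing the intersection of $I$ with every non-empty open subset of $Z$. Evaluation at the points of $I$ gives a homomorphism $R\to k'$ whose kernel is the ideal of $Z$. We can therefore choose $O$ so that this homomorphism lands in $O$ and reduces to $\hx$. For each point of $I$, choose a filtration which attains $M$. By Lemma \ref{lem limit}, their limit $\lambda$ has norm one and $\mu(x,\lambda)\le c$.

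For (3), let $\lambda$ and $\lambda'$ attain $M(x)$. Then $\mu(x,\lambda+\lambda')\le2M(x)<0$, so $\lambda+\lambda'$ is non-trivial. If the two filtrations differ on $V$, then a common adapted basis shows that $\|\lambda+\lambda'\|<2$. Rescaling $\lambda+\lambda'$ to have norm one then contradicts the definition of $M(x)$.
\end{proof}

Tensor filtrations also describe the fibres of the map defined by the invariants. For a field extension $k'/k$, a tensor filtration \emph{over $k'$} is a filtration of each $W\otimes k'$ satisfying (F1) and (F2). Suppose that $\mu(x,\lambda)\le0$. We define the \emph{limit} $\gr_\lambda\hx$ to be the tensor functor $W\mapsto\gr_\lambda(W\otimes k')$, together with a linear form on $\gr_\lambda(W\otimes k')$ for each $W\subset R_r$. This form is induced by $\hx$ in degree zero and vanishes in the other degrees. An isomorphism of limits is an isomorphism of tensor functors which matches the linear forms; it need not preserve degrees.

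\begin{thm}\label{thm Sequiv}
Two lifts $\hx$ and $\hx'$ agree on $R^H$ if and only if, over some extension of $k$, there are tensor filtrations $\lambda$ and $\lambda'$ with $\mu(x,\lambda)\le0$, $\mu(x',\lambda')\le0$ and $\gr_\lambda\hx\cong\gr_{\lambda'}\hx'$.
\end{thm}
\begin{proof}
An invariant $f\in R_r^H$ defines an $H$-map $k\to kf$, and $\hx(f)$ is the value of the linear form of $\gr_\lambda\hx$ on the image of $1$. So isomorphic limits give equal values.

Conversely, suppose that $\hx$ and $\hx'$ agree on $R^H$. For each approximation $\alpha$, the $G_\alpha$-invariant functions on $E_\alpha\times T_\alpha$ agree at $(\hx,t_\alpha)$ and $(\hx',t_\alpha)$. So the two orbit closures contain a common closed orbit. By Theorem \ref{thm red} there are 1-PSs $\rho_\alpha,\rho_\alpha'$ and $g_\alpha\in G_\alpha$ with
\[ g_\alpha\cdot\lim_{s\to0}\rho_\alpha(s)(\hx,t_\alpha)=\lim_{s\to0}\rho'_\alpha(s)(\hx',t_\alpha). \]
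A 1-PS identifies each $W\in\cW$ with its associated graded space, and the limit of a filtered map with its associated graded map. Hence $g_\alpha$ gives isomorphisms $\gr_{\rho_\alpha}W\cong\gr_{\rho'_\alpha}W$ which are compatible with the maps, tensor products and linear forms recorded in $\alpha$. The ultraproducts of the $\rho_\alpha$, $\rho'_\alpha$ and $g_\alpha$ give $\lambda$, $\lambda'$ and the isomorphism over $k'=k^I/\cU$.
\end{proof}

\subsection{The filtrations which occur}

\begin{prop}\label{prop occur}
A real filtration $F$ of an observable representation $V$ is induced by a real tensor filtration if and only if every $H$-invariant tensor has non-negative $F$-weight.
\end{prop}
\begin{proof}
The condition is necessary by (F1). Suppose that it holds and that $F$ is non-trivial. Then every $H$-map between tensor spaces is filtered for $F$.

Let $w$ be a tensor with $\wt_F(w)\ge0$. If $w$ were stable, Lemmas \ref{lem cov} and \ref{lem neg} would give $H$-maps $\sigma_j$ between tensor spaces such that $\sum_j\sigma_j(w^{\otimes j})$ has negative $F$-weight, which is impossible. So by Theorem \ref{thm HM} there is a real tensor filtration of norm one for which $w$ has non-negative weight.

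Apply this to the direct sum of each finite set of such tensors, and take a limit using Lemma \ref{lem limit}. We obtain $\lambda$ of norm one such that $\wt_F(w)\ge0$ implies $\wt_\lambda(w)\ge0$ for every tensor $w$. Let $a,b\in\RR^n$ be the weights of $F$ and $\lambda$ in a common adapted basis of $V$. Taking $w$ to be a product of basis vectors and dual basis vectors, we see that $m\cdot a\ge0$ implies $m\cdot b\ge0$ for all $m\in\ZZ^n$. Hence $b$ is a positive multiple of $a$, and we rescale $\lambda$.
\end{proof}

\begin{rmk}\label{rmk needed}
Every non-trivial $F$ as above with rational weights $a$ is needed in Theorem \ref{thm HM} ii). Fix an adapted basis. Let $w$ be the direct sum of a basis of $F^0\End(V)$ and finitely many products of basis vectors and dual basis vectors, whose exponents generate the half-space $m\cdot a\ge0$. Then $w$ is not stable. If $\wt_\lambda(w)\ge0$, then the diagonal matrices preserve the filtration of $V$ given by $\lambda$, so our basis is adapted to $\lambda$. It follows that $\lambda$ induces a multiple of $F$. Thus no other filtration of $V$ detects that $w$ is not stable.
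\end{rmk}

\section{The Kempf--Ness theorem}\label{sec KN}

In this section $k=\CC$ and $V$ is an observable representation with a Hermitian norm. We write $G=\GL(V)$, and $K\subset G$ for the unitary group. Every Hermitian norm on $V$ has the form $q_g(v)=\|gv\|$ with $g\in G$, which identifies the space of such norms with $K\backslash G$. The induced norm on a tensor space is $q_g(t)=\|gt\|$. Put
\[ \cQ'=\{q:\ q(t)\le\|t\|\text{ for every $H$-invariant tensor } t\}. \]
The main step is to show that $\cQ'$ is the closure $\cQ$ of the set of norms defined by loops.

\subsection{Analytic preliminaries}

Let $\mathbb D$ be the open unit disc. We use the following four results.

\begin{enumerate}[label=(A\arabic*)]
\item (Wiener--Masani \cite{WM}.) Let $h:S^1\to G$ be measurable, with $h$ and $h^{-1}$ bounded. Then there is a holomorphic map $\phi:\mathbb D\to G$, with $\phi$ and $\phi^{-1}$ bounded, whose radial limits satisfy $\phi^*\phi=h^*h$ almost everywhere. Equivalently, $\phi(z)\in Kh(z)$ for almost all $z\in S^1$.
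\item (Poletsky \cite{Poletsky}.) Let $u\ge0$ be a continuous function on a domain $\Omega\subset\CC^N$. Then
\[ Pu(g)=\inf\Big\{\int_{S^1}u\circ\psi\ :\ \psi:\overline{\mathbb D}\to\Omega\text{ holomorphic},\ \psi(0)=g\Big\} \]
is plurisubharmonic (psh) on $\Omega$.
\item (Ohsawa--Takegoshi \cite{OT}.) Let $\varphi$ be psh on a Stein manifold $Z$ of dimension $n$, and let $s$ be a holomorphic function with $ds\ne0$ along $Z'=\{s=0\}$. For every holomorphic $(n-1)$-form $\eta'$ on $Z'$ for which the right side below is finite, there is a holomorphic $n$-form $\eta$ on $Z$ with $\eta=\eta'\wedge ds$ along $Z'$ and
\[ \int_Z\frac{|\eta|^2e^{-\varphi}}{(1+|s|^2)^2}\le C\int_{Z'}|\eta'|^2e^{-\varphi}, \]
where $C$ is an absolute constant.
\item (Zhang; Franks--Walter \cite[Theorem 1.1]{FW}.) Let $w$ be a vector in a representation of $G$ with a $K$-invariant Hermitian norm, and let $\Pi_D$ be the orthogonal projection of the $D$th tensor power onto its $G$-invariants. Then
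\[ \limsup_{D\to\infty}\|\Pi_Dw^{\otimes D}\|^{1/D}=\inf_{g\in G}\|gw\|. \]
\end{enumerate}

The variety $G/H$ need not be Stein. The next lemma shows that it is enough for it to be quasi-affine.

\begin{lemma}\label{lem psh}
Let $Q$ be a smooth irreducible quasi-affine variety, $A\subset Q$ a compact set and $y\in Q$. Suppose that $|f(y)|\le\sup_A|f|$ for every holomorphic function $f$ on $Q$. Then $\varphi(y)\le\sup_A\varphi$ for every psh function $\varphi\ge0$ on $Q$.
\end{lemma}
\begin{proof}
We may assume that $n=\dim Q>0$. Choose regular functions $s_1,\dots,s_n$ on $Q$ which are local coordinates centred at $y$. Choose an affine open neighbourhood $Q_0$ of $y$ on which $ds_1\wedge\dots\wedge ds_n$ does not vanish and on which $y$ is the only common zero of the $s_i$.

For $m\ge1$, apply (A3) successively to the submanifolds $\{s_{j+1}=\dots=s_n=0\}$ of $Q_0$ for $j=1,\dots,n$, using the psh weight $m\varphi+2\sum_{i<j}\log(1+|s_i|^2)$. We obtain a holomorphic $n$-form $\eta_m$ on $Q_0$, equal to $ds_1\wedge\dots\wedge ds_n$ at $y$, with
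\[ \int_{Q_0}|\eta_m|^2e^{-m\varphi}\prod_i(1+|s_i|^2)^{-2}\le C_1e^{-m\varphi(y)}. \]
The constants $C_i$ in this proof do not depend on $m$. The functions $\varphi$ and $s_i$ are locally bounded on $Q$. So $\eta_m$ is locally square integrable on $Q$, and therefore extends holomorphically across $Q\setminus Q_0$.

As $Q$ is quasi-affine, its anticanonical bundle has a regular section which does not vanish at $y$. Multiplying by a suitable such section turns $\eta_m$ into a holomorphic function $f_m$ with $f_m(y)=1$.

Let $c>\sup_A\varphi$. By upper semicontinuity, $\varphi<c$ on a relatively compact neighbourhood of $A$. The integral of $|f_m|^2$ over this neighbourhood, for a fixed volume form, is at most $C_2e^{m(c-\varphi(y))}$. The hypothesis and the mean value inequality give
\[ 1\le\sup_A|f_m|^2\le C_3e^{m(c-\varphi(y))}. \]
Letting $m\to\infty$, we obtain $\varphi(y)\le c$.
\end{proof}

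\subsection{The norms defined by loops}

\begin{lemma}\label{lem loop}
Let $h$ be a loop in $H$ and let $\phi$ be as in {\rm(A1)}. Then $q_h=q_{\phi(0)}$, and this norm lies in $\cQ'$.
\end{lemma}
\begin{proof}
If $p(0)=v$, then $\int\|hp\|^2=\int\|\phi p\|^2\ge\|\phi(0)v\|^2$. Equality holds for the bounded holomorphic function $p=\phi^{-1}\phi(0)v$, which is the $L^2$ limit of its Taylor polynomials. This proves the first claim. If $t$ is an $H$-invariant tensor, then $\|\phi(z)t\|=\|h(z)t\|=\|t\|$ almost everywhere on $S^1$. So $\|\phi(0)t\|\le\|t\|$ by the maximum principle.
\end{proof}

\begin{lemma}\label{lem hull}
If $q_g\in\cQ'$, then $|f(g)|\le\sup_K|f|$ for every holomorphic function $f$ on $G$ which is invariant under right translation by $H$.
\end{lemma}
\begin{proof}
A representation of $G$ with a $K$-invariant Hermitian norm embeds isometrically in a tensor space, as one sees by splitting it orthogonally into irreducibles. So $\|gt\|\le\|t\|$ for every $H$-invariant vector $t$ in any such representation.

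Suppose first that $f$ is regular. Let $W_n$ be the span of the left translates of $f^n$, with the norm of $L^2(K)$. It consists of polynomials of degree $O(n)$ in the matrix entries and $\det^{-1}$, so $\dim W_n$ grows at most polynomially. Let $e_a\in W_n^*$ be evaluation at $a\in G$. Then $e_a=a\cdot e_1$ and $e_1$ is $H$-invariant, so $\|e_g\|\le\|e_1\|$. The function $a\mapsto\|e_a\|^2$ is constant on $K$. Its integral over $K$ is $\dim W_n$, as one computes using an orthonormal basis. Hence
\[ |f(g)|^n\le\|e_g\|\,\|f^n\|_{L^2(K)}\le(\dim W_n)^{1/2}\sup_K|f|^n. \]
Taking $n$th roots and letting $n\to\infty$ proves the claim for regular $f$.

In general, convolve $f$ on the left with an approximate identity on $K$ consisting of $K$-finite functions. The convolutions are holomorphic and right $H$-invariant, and they converge to $f$ uniformly on compact sets. Each is a matrix coefficient of a finite dimensional holomorphic representation of $G$, and hence is regular.
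\end{proof}

\begin{prop}\label{prop dense}
We have $\cQ=\cQ'$.
\end{prop}
\begin{proof}
The set $\cQ'$ is closed, so $\cQ\subset\cQ'$ by Lemma \ref{lem loop}. For the other inclusion, use the operator norm to define
\[ \delta(a,b)=\log\max\big(\|ab^{-1}\|,\|ba^{-1}\|\big)\qquad(a,b\in G). \]
This is invariant under right translations and descends to a metric on $K\backslash G$ inducing the usual topology. The function $u(a)=\inf_{b\in H}\delta(a,b)$ is continuous, non-negative and right $H$-invariant, and it vanishes on $K$.

Apply (A2) to the domain $G\subset\End(V)$. The function $Pu$ is psh and right $H$-invariant, and $0\le Pu\le u$. So it descends to a psh function on the quasi-affine variety $G/H$ which vanishes on the image of $K$.

Let $q_g\in\cQ'$. By Lemmas \ref{lem hull} and \ref{lem psh}, $Pu(g)=0$. Thus for every $\varepsilon>0$ there is a holomorphic map $\psi:\overline{\mathbb D}\to G$ with $\psi(0)=g$ and $\int_{S^1}u\circ\psi<\varepsilon$. Divide $S^1$ into arcs on which $\psi$ varies by less than $\varepsilon$ with respect to $\delta$. On each arc choose a point $z_j$, and an element $h_j\in H$ with $\delta(\psi(z_j),h_j)<u(\psi(z_j))+\varepsilon$. These elements define a loop $h$ with $\int_{S^1}\delta(\psi,h)<4\varepsilon$.

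Let $\phi$ be given by (A1) for this loop. The function $\delta(\psi(z),\phi(z))$ is bounded and subharmonic on $\mathbb D$, because $\psi\phi^{-1}$ and $\phi\psi^{-1}$ are bounded and holomorphic. Its radial limits equal $\delta(\psi,h)$ almost everywhere. Therefore $\delta(g,\phi(0))<4\varepsilon$. As $q_h=q_{\phi(0)}$ and $\varepsilon$ was arbitrary, $q_g\in\cQ$.
\end{proof}

\subsection{Stability and the minimal length}

\begin{proof}[Proof of Theorem \ref{thm KN}]
The geodesics in $K\backslash G$ are the curves $s\mapsto q_{\exp(-s\xi)g}$ with $\xi$ Hermitian. For every tensor $t$, the function $q\mapsto q(t)^2$ is convex along them, being a sum of exponentials with non-negative coefficients. Hence $\cQ=\cQ'$ is convex.

Hermitian operators $\xi$ correspond bijectively to real filtrations of $V$, by giving each eigenvector its eigenvalue as weight. On the ray $q_{\exp(-s\xi)}$ with $s\ge0$, the norm of a tensor $t$ is non-increasing if $\wt_\xi(t)\ge0$, and is unbounded otherwise. So this ray lies in $\cQ'$ if and only if all invariant tensors have non-negative weight. Together with Proposition \ref{prop occur}, this proves iii).

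For i) we may assume $c\ge\|v\|$. The set $\{q\in\cQ:q(v)\le c\}$ is then closed and convex, and it contains $\|-\|$. So it is non-compact if and only if it contains a ray starting at $\|-\|$. By iii), this happens if and only if $\wt_\lambda(v)\ge0$ for some non-trivial real tensor filtration $\lambda$. By Theorem \ref{thm HM}, this means that $v$ is not stable.

For ii), let $f$ be a homogeneous invariant of degree $d>0$. If $p\in V[z]$ has $p(0)=v$, then $|f\circ p|^{2/d}$ is subharmonic. So for every loop $h$,
\[ |f(v)|^{2/d}\le\int_{S^1}|f(p)|^{2/d}=\int_{S^1}|f(hp)|^{2/d}\le\|f\|_\infty^{2/d}\int_{S^1}\|hp\|^2. \]
Hence the supremum in ii) is at most the infimum.

For the opposite inequality, let $0<c<\inf_hq_h(v)=\min_{q\in\cQ}q(v)$; note that $c<\|v\|$. For $\varepsilon>0$ and a finite set $\Sigma$ of $H$-invariant tensors of norm one, put
\[ B_{\Sigma,\varepsilon}=\{q:\ q(v)\le\|v\|\text{ and } q(t)\le e^\varepsilon\text{ for all } t\in\Sigma\}. \]
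These sets are closed and convex, they contain $\|-\|$, and they form a decreasing family whose intersection is compact by i). One of them is compact. Otherwise each would contain a ray from $\|-\|$, and so would their intersection, as the sphere of directions is compact. The intersection misses the closed set $\{q:q(v)\le c\}$, so some $B_{\Sigma,\varepsilon}$ misses it too. Fix this $\Sigma$ and $\varepsilon$.

For every Hermitian norm $q$, we now have either $q(v)>c$ or $q(t)>e^\varepsilon$ for some $t\in\Sigma$. So for each $N\ge1$ the tensor
\[ w=\Big((v/c)^{\otimes N},\ \big((e^{-\varepsilon}t)^{\otimes N}\big)_{t\in\Sigma}\Big) \]
satisfies $\inf_{g\in G}\|gw\|\ge1$. By (A4), there is a non-zero $G$-invariant homogeneous polynomial $F$ of some degree $D>0$ with $|F(w)|\ge2^{-D}\|F\|_\infty$.

Split $F$ into its $D+1$ bihomogeneous components with respect to the two entries of $w$. Each component is $G$-invariant, and its supremum norm is at most $\|F\|_\infty$, by averaging over a circle. So some non-zero component $F'$, of bidegree $(d,j)$ with $d+j=D$, satisfies $|F'(w)|\ge4^{-D}\|F'\|_\infty$. The polynomial
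\[ f(v')=F'\big(v'^{\otimes N},(t^{\otimes N})_{t\in\Sigma}\big) \]
on $V$ is $H$-invariant of degree $Nd$. It satisfies
\[ \|f\|_\infty\le(1+|\Sigma|)^{D/2}\|F'\|_\infty\quad\text{and}\quad|f(v)|=c^{Nd}e^{N\varepsilon j}|F'(w)|\ne0. \]
With $C=4(1+|\Sigma|)^{1/2}$, we conclude that
\[ |f(v)|\ge(c^N/C)^d\,(e^{N\varepsilon}/C)^j\,\|f\|_\infty. \]
Take $N$ so large that $e^{N\varepsilon}>C$. Then $d>0$, as otherwise $f$ would be a constant with $|f|>\|f\|_\infty$. Therefore $(|f(v)|/\|f\|_\infty)^{1/Nd}\ge c\,C^{-1/N}$. Letting $N\to\infty$ shows that the supremum in ii) is at least $c$.
\end{proof}

\section{Quotients of unstable HKKN strata}\label{sec strata}

Let $S_\beta\cong G\times^{P_\beta}Y_\beta^{ss}$ be an unstable stratum for a linear action of a reductive group $G$ on a projective scheme, and write $P_\beta=U_\beta\rtimes L_\beta$. We follow the notation of \cite{Kirwan,HJ}. There is an affine retraction $Y_\beta^{ss}\to Z_\beta^{ss}$, and $Z_\beta^{ss}$ has a projective good $L_\beta$-quotient $M_\beta$. For a closed $P_\beta$-invariant subscheme $Y\subset Y_\beta^{ss}$, we obtain an affine $P_\beta$-invariant morphism $\pi:Y\to M_\beta$.

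Let $\chi$ be a character of $P_\beta$ and let $y\in Y$. Choose an affine open neighbourhood $M'$ of $\pi(y)$ and put $Y'=\pi^{-1}(M')$. We say that $y$ is \emph{$\chi$-(semi)stable}, or that a tensor filtration of $P_\beta$ \emph{has a limit at $y$}, if this holds on $Y'$ in the sense of Example \ref{ex affine}.

Having a limit does not depend on $M'$. To see this, it suffices to compare $M'$ with a principal open subset $M'_g$. An equivariant morphism from $\pi^{-1}(M'_g)$ to a representation extends equivariantly to $Y'$ after multiplication by a power of $g$, and this only rescales its value at $y$. By Theorem \ref{thm HM}, $\chi$-(semi)stability is then also independent of $M'$.

\begin{proof}[Proof of Theorem \ref{thm strata}]
The criteria in i) and ii) follow from Theorem \ref{thm HM} and Example \ref{ex affine}.

For the quotient, fix a very ample line bundle $\cO(1)$ on $M_\beta$, and take the sets $M'$ to be non-vanishing loci of its sections. The stable locus is covered by finitely many sets $Y'_f$, each with an affine geometric quotient. After raising the $f$ to powers and multiplying them by positive powers of these sections, they become invariant sections over $Y$ of a single line bundle $\pi^*\cO(m)\otimes k_\chi^{\otimes d}$, with the same non-vanishing loci. Their ratios are invariant functions, so the affine quotients glue to a geometric quotient, to which this line bundle descends. The descended sections have affine non-vanishing loci which cover the quotient, so the quotient is quasi-projective.

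For iii), suppose first that $U_\beta$ acts freely on $Y$. Then each $Y'$ is a principal $U_\beta$-bundle over an affine scheme; this is the local form of the $\widehat U$-theorem (\cite[\S7]{BDHK2}, \cite{HHJ}). Let $\lambda$ have a limit at $y\in Y'$, and let $W\to W''$ be a surjection of representations. By Lemma \ref{lem exact}, the identity of $W''$ lifts to an equivariant morphism $Y'\to\Hom(W'',W)$. Its value at $y$ is a linear section of non-negative weight, so $F^\gamma W\to F^\gamma W''$ is surjective for all $\gamma$. Dually, every subrepresentation carries the induced filtration. Hence $\lambda$ is exact.

Conversely, suppose that the $U_\beta$-stabiliser of $y$ is non-trivial, and let $N\ne0$ lie in its Lie algebra. For every equivariant morphism $\sigma$ from $Y'$ to a representation, $N$ kills $\sigma(y)$. So the monodromy filtration $\lambda_N$ of Example \ref{ex filt} has a limit at $y$. It is trivial on irreducible representations, on which $U_\beta$ acts trivially, but it is non-trivial on a faithful representation. An exact tensor filtration has the same weights on a representation as on the sum of its composition factors, so $\lambda_N$ is not exact.
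\end{proof}

\begin{ex}
Let $\tau$ be a HN type, of any length, for sheaves on a polarised projective scheme. The isomorphism classes of sheaves of type $\tau$ are the orbits of a parabolic group $P_\tau$ on a closed subscheme $Y_\tau^{ss}\subset Y_\beta^{ss}$, for a HKKN stratum of a suitable Quot scheme (see \cite{HK} and \cite[\S2]{HJ}). Theorem \ref{thm strata} applies to $Y_\tau^{ss}$ for every character $\chi$ of $P_\tau$, however the spaces of homomorphisms between the HN subquotients jump. It characterises the $\chi$-stable sheaves, which have a quasi-projective moduli space. A sheaf with non-trivial unipotent automorphisms is never stable in the sense of Definition \ref{def stable}. For such sheaves, Theorem \ref{thm strata} i) still characterises semistability, and Theorem \ref{thm Sequiv} describes which of them are identified by the semi-invariants.
\end{ex}

\begin{thebibliography}{99}

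\bibitem{Alper} J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier \textbf{63} (2013), 2349--2402.

\bibitem{Andre} Y.~Andr\'e, \emph{Slope filtrations}, Confluentes Math. \textbf{1} (2009), 1--85.

\bibitem{AK} Y.~Andr\'e and B.~Kahn, \emph{Nilpotence, radicaux et structures mono\"idales} (with an appendix by P.~O'Sullivan), Rend. Sem. Mat. Univ. Padova \textbf{108} (2002), 107--291.

\bibitem{Handbook} G.~B\'erczi, B.~Doran, T.~Hawes and F.~Kirwan, \emph{Constructing quotients of algebraic varieties by linear algebraic group actions}, Handbook of group actions, Vol.~IV, Int. Press, 2018, 341--446.

\bibitem{BDHK} G.~B\'erczi, B.~Doran, T.~Hawes and F.~Kirwan, \emph{Geometric invariant theory for graded unipotent groups and applications}, J. Topology \textbf{11} (2018), 826--855.

\bibitem{BDHK2} G.~B\'erczi, B.~Doran, T.~Hawes and F.~Kirwan, \emph{Projective completions of graded unipotent quotients}, arXiv:1607.04181.

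\bibitem{BK} G.~B\'erczi and F.~Kirwan, \emph{Moment maps and cohomology of non-reductive quotients}, arXiv:1909.11495.

\bibitem{BBHM} A.~Bia{\l}ynicki-Birula, G.~Hochschild and G.~D.~Mostow, \emph{Extensions of representations of algebraic linear groups}, Amer. J. Math. \textbf{85} (1963), 131--144.

\bibitem{CCRSW} R.~Coifman, M.~Cwikel, R.~Rochberg, Y.~Sagher and G.~Weiss, \emph{A theory of complex interpolation for families of Banach spaces}, Adv. Math. \textbf{43} (1982), 203--229.

\bibitem{CM} G.~Cooper and L.~Modin, \emph{Intrinsic non-reductive geometric invariant theory and moduli spaces of principal bundles with non-reductive structure groups}, arXiv:2610.38837.

\bibitem{Deligne} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{Demailly} J.-P.~Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992), 361--409.

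\bibitem{DK} B.~Doran and F.~Kirwan, \emph{Towards non-reductive geometric invariant theory}, Pure Appl. Math. Q. \textbf{3} (2007), 61--105.

\bibitem{FW} C.~Franks and M.~Walter, \emph{Minimal length in an orbit closure as a semiclassical limit}, arXiv:2004.14872.

\bibitem{GM} D.~Greb and C.~Miebach, \emph{Hamiltonian actions of unipotent groups on compact K\"ahler manifolds}, arXiv:1805.02551.

\bibitem{Grosshans} F.~Grosshans, \emph{Algebraic homogeneous spaces and invariant theory}, Lecture Notes in Math. 1673, Springer, 1997.

\bibitem{HHJ} E.~Hamilton, V.~Hoskins and J.~Jackson, \emph{Relative geometric invariant theory: reductive and non-reductive}, arXiv:2609.05942.

\bibitem{HJ} V.~Hoskins and J.~Jackson, \emph{Quotients by parabolic groups and moduli spaces of unstable objects}, arXiv preprint, 2021.

\bibitem{HK} V.~Hoskins and F.~Kirwan, \emph{Quotients of unstable subvarieties and moduli spaces of sheaves of fixed Harder--Narasimhan type}, Proc. London Math. Soc. \textbf{105} (2012), 852--890.

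\bibitem{Kempf} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978), 299--316.

\bibitem{KN} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Algebraic geometry (Copenhagen, 1978), Lecture Notes in Math. 732, Springer, 1979, 233--243.

\bibitem{King} A.~King, \emph{Moduli of representations of finite dimensional algebras}, Quart. J. Math. \textbf{45} (1994), 515--530.

\bibitem{Kirwan} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Mathematical Notes 31, Princeton University Press, 1984.

\bibitem{Modin} L.~Modin, \emph{Moduli spaces for $\Theta$-strata and non-reductive quotients}, arXiv:2505.22812.

\bibitem{Mumford} D.~Mumford, J.~Fogarty and F.~Kirwan, \emph{Geometric invariant theory}, third ed., Springer, 1994.

\bibitem{Nagata} M.~Nagata, \emph{On the fourteenth problem of Hilbert}, Proc. Internat. Congress Math. 1958, Cambridge Univ. Press, 1960, 459--462.

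\bibitem{OT} T.~Ohsawa and K.~Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. \textbf{195} (1987), 197--204.

\bibitem{OS} P.~O'Sullivan, \emph{The generalised Jacobson--Morosov theorem}, Mem. Amer. Math. Soc. \textbf{207} (2010), no.~973.

\bibitem{Poletsky} E.~Poletsky, \emph{Plurisubharmonic functions as solutions of variational problems}, Proc. Sympos. Pure Math. 52, Part 1, Amer. Math. Soc., 1991, 163--171.

\bibitem{Saavedra} N.~Saavedra Rivano, \emph{Cat\'egories tannakiennes}, Lecture Notes in Math. 265, Springer, 1972.

\bibitem{WM} N.~Wiener and P.~Masani, \emph{The prediction theory of multivariate stochastic processes I}, Acta Math. \textbf{98} (1957), 111--150.

\end{thebibliography}

\end{document}
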